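# Generalized Shalika periods, theta lifts, and the Ginzburg–Rallis conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Restrict a cusp form on $\mathrm{GL}_{2n}$ to $\mathrm{Sp}_{2n}$ and take its theta lift to the orthogonal group of a quaternion algebra $D$. We show that these lifts are, up to closure, the products of two generalized Shalika coefficients of the Jacquet–Langlands transfer to $\mathrm{GL}_n(D)$. For $n=3$ we deduce, for every cuspidal representation, that a nonzero central value of the partial exterior cube $L$-function forces a nonzero Ginzburg–Rallis period on a unique inner form. The full Ginzburg–Rallis conjecture follows under a weak bound towards temperedness at the archimedean and ramified places.

## 1. Introduction

Let $F$ be a number field, $\mathbb A$ its adeles, and $\psi$ a nontrivial character of $F\backslash\mathbb A$. Write $[X]=X(F)\backslash X(\mathbb A)$. Let $D$ be a quaternion algebra over $F$, possibly split, with norm $\nu$, trace $\tau$ and bilinear form $(x,y)=\tau(x\bar y)$.

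Put $G=\mathrm{GL}_{2n}$ and $G'=\mathrm{GL}_n(D)$. Let $U^\pm\subset G'$ be the upper and lower unitriangular groups, with characters
$$\psi^+(u)=\psi\Big(\sum\tau(u_{j,j+1})\Big),\qquad \psi^-(u)=\psi\Big(\sum\tau(u_{j+1,j})\Big).$$
Embed $D^\times$ in $G'$ as scalar matrices. The *generalized Shalika coefficient* of an automorphic form $\varphi$ on $G'$ is
$$\mathrm{Sh}\,\varphi(b)=\int_{[U^+]}\varphi(ub)\psi^+(u)\,du,\qquad b\in D_{\mathbb A}^\times .$$
For split $D$, this is the global form of the models with $2\times2$ blocks studied by C. Zhang [Z] through the theta correspondence.

The main arithmetic question about these coefficients concerns $n=3$. Let $\pi$ be a unitary cuspidal representation of $\mathrm{GL}_6(\mathbb A)$ with central character $\chi^2$, and put $L(s)=L(s,\pi,\wedge^3\otimes\chi^{-1})$. Let $\pi^D$ be the Jacquet–Langlands transfer of $\pi$, or $0$ if there is none. The Ginzburg–Rallis period is
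$$\mathcal P_D(\varphi)=\int_{[PD^\times]}\mathrm{Sh}\,\varphi(b)\,\chi^{-1}(\nu(b))\,db .$$
Call $D$ *distinguished* if $\mathcal P_D$ is nonzero on $\pi^D$.

**Conjecture** (Ginzburg–Rallis [GR, §4]). *$L(\frac12)\ne0$ if and only if there is a unique distinguished $D$.*

### Previous results

Ginzburg and Rallis represented $L(s)$ by an integral over $\mathrm{GSp}_6$ and applied the Siegel–Weil formula at its centre. Local multiplicities were studied in [JSZ] and [Wan], among others.

The best global result I know is due to Pollack, Wan and Zydor [PWZ]: if $\chi=1$, $L(\frac32)\neq0$ and the *split* algebra is distinguished, then $L(\frac12)\ne0$. I know of no earlier result that produces a period from the $L$-value, or that treats nonsplit $D$. The statement is still recorded as a conjecture in [GMZ].

### New results

Let $\lambda_1\ge\dots\ge\lambda_6$ be the real exponents of the Langlands parameter of $\pi_v$. Put $\Lambda(\pi_v)=\lambda_1+\lambda_2+\lambda_3$. This is $0$ when $\pi_v$ is tempered.

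**Theorem A.** *Let $\pi$ and $\chi$ be as above, and let $S$ be a finite set of places containing the archimedean ones.*

1. *There is at most one distinguished $D$. There is one if and only if the Ginzburg–Rallis zeta integral (6.1) is not identically zero at its central point.*
2. *If $\pi$ and $\chi$ are unramified outside $S$ and $L^S(\frac12)\ne0$, then a distinguished $D$ exists.*
3. *If a distinguished $D$ exists and $\Lambda(\pi_v)<\frac12$ for all $v\in S$, then $L^S(s)$ does not vanish at $\frac12$.*

*In particular, the conjecture holds whenever $\Lambda(\pi_v)<\frac12$ at the archimedean places and at the places where $\pi$ or $\chi$ ramifies.*

Parts 1 and 2 have no local hypotheses. In part 3 one may take $S$ to be just the archimedean places. I have not removed the bound on $\Lambda$, which would follow from the Ramanujan conjecture. It only excludes central poles of finitely many local factors.

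Theorem A comes from a result valid for every $n$. In §2 we define the theta lift $\Theta(\varphi,\phi)$ of $\varphi|_{\mathrm{GSp}_{2n}}$. It is a function on $D_{\mathbb A}^\times\times D_{\mathbb A}^\times$. Here $\phi$ lies in the space $\mathcal S_0$ of Schwartz functions on $D_{\mathbb A}^n$ that are polynomials times a Gaussian at infinity.

All representations are taken on smooth vectors. Put $\Pi=\overline{\pi^D}\,\hat\otimes\,\pi^D$ and $\mathrm{Sh}_2=\overline{\mathrm{Sh}}\otimes\mathrm{Sh}$.

**Theorem B.** *Let $\pi$ be a unitary cuspidal representation of $\mathrm{GL}_{2n}(\mathbb A)$. Let $\Theta_D(\pi)$ be the span of the $\Theta(\varphi,\phi)$ with $\varphi\in\pi$ and $\phi\in\mathcal S_0$.*

1. *For each factorizable $\phi\in\mathcal S_0$, the $\varphi$ with $\Theta(\varphi,\phi)\in\mathrm{Sh}_2(\Pi)$ are dense in $\pi$.*
2. *The $\kappa\in\Pi$ with $\mathrm{Sh}_2\kappa\in\Theta_D(\pi)$ are dense in $\Pi$.*

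*Thus $\Theta_D(\pi)$ and $\overline{\mathrm{Sh}(\pi^D)}\otimes\mathrm{Sh}(\pi^D)$ have the same closure for locally uniform convergence, the bar denoting complex conjugation.*

For $n=1$ this is Shimizu's realization of the Jacquet–Langlands correspondence.

### Method and credits

We prove Theorem B by a new comparison of relative trace formulas.

- The fundamental lemma (§3) uses row-by-row Fourier transforms, as in [Z], and Jacquet's uncertainty method for Kloosterman integrals [J]. The use of the Weil representation of $\mathrm{SL}_2$ follows Beuzart-Plessis [BP]. Mao and Wan [MaW] recently used twisted Fourier transforms to reach the whole Hecke algebra in a different comparison.
- Section 4 removes the need for smooth transfer. It develops ideas of Shalika, Howe, [JSZ] and [AGK].
- The passage from Theorem B to Theorem A is the see-saw argument of Harris and Kudla [HK].

## 2. Theta lifts and orbital integrals

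Identify $M_{2n}$ with $M_n(M_2)$. Let $\dagger$ denote the conjugate transpose for the quaternion involution of $M_2$. Then $H=\{h:hh^\dagger=1\}$ is $\mathrm{Sp}_{2n}$.

Put $e=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. For a symmetric $n\times n$ matrix $m$, put $\mathbf n(m)=1+(m_{jk}e)\in H$. We use the Schrödinger model of the Weil representation $\omega$ of $H$ on $\mathcal S(D^n)$ in which
$$\omega(\mathbf n(m))\phi(x)=\psi\Big(\tfrac12\sum m_{jk}(x_j,x_k)\Big)\phi(x).$$
Fourier transforms on $D$ have kernel $\psi((x,y))$, and additive measures are self-dual. For $n=1$ and split $D$, the element $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ acts by $\phi\mapsto\hat\phi$.

Put $a(t)=\mathrm{diag}(1,t_1,\dots,1,t_n)$. For $b=(b_1,b_2)\in D_{\mathbb A}^\times\times D_{\mathbb A}^\times$, put
$$\mu=\nu(b_2)/\nu(b_1),\qquad a_\mu=a(\mu,\dots,\mu),\qquad \phi^b(x)=|\mu|^n\phi(b_1^{-1}xb_2).$$
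Then $\omega(h)\phi^b=(\omega(a_\mu^{-1}ha_\mu)\phi)^b$. Define
$$\theta(h,\phi)=\sum_{x\in D^n}\omega(h)\phi(x),\qquad \Theta(\varphi,\phi)(b)=\int_{[H]}\varphi(ha_\mu)\,\theta(h,\phi^b)\,dh .$$
Multiplying $b_2$ by an idele $z$ has the same effect as translating $\varphi$ by $z$.

Let $N\subset G$ be the lower unitriangular group, with $\psi_N(u)=\psi(\sum u_{j+1,j})$. Let $U\subset N$ be its subgroup of $2\times2$ block unitriangular matrices. In block notation, $\psi_N(u)=\psi(\sum\tau(u_{j+1,j}e))$ on $U$. The sets
$$G^{\rm reg}=U\,\{a(t)\}\,H,\qquad G'^{\rm reg}=U^-\,(D^\times)^n\,U^+$$
are open, and both factorizations are unique.

Over a completion of $F$, for $x\in(D^\times)^n$, put $a_x=a(\nu(x_1),\dots,\nu(x_n))$ and
$$O(f,\phi;x)=|\det a_x|\int_U\int_H f(ua_xh)\,\psi_N(u)\,\omega(h)\phi(x)\,dh\,du,$$
$$O'(f';x)=\int_{U^-}\int_{U^+}f'(u^-\mathrm{diag}(x)u^+)\,\psi^-(u^-)\psi^+(u^+)\,du^+du^- .$$
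We say that $(f,\phi)$ *matches* $f'$ if these two functions of $x$ are equal.

Call $f$ *regular* if $f\in C_c^\infty(G^{\rm reg})$. Call $f'$ *regular* if it is the extension by zero of a product $\alpha^-(u^-)\beta(x)\alpha^+(u^+)$ of the following kind: $\alpha^\pm\in C_c^\infty(U^\pm)$, $\beta\in\mathcal S(D^n)$, and the $|\nu(x_j)|^{\pm1}$ are bounded on the support of $\beta$. Such an $f'$ is a Schwartz function on $G'$.

**Lemma 2.1.** *Every pair $(f,\phi)$ with $f$ regular matches a regular $f'$. The closed span of the regular $f'$ that match such pairs with $\phi\in\mathcal S_0$ contains $C_c^\infty(G'^{\rm reg})$.*

*Proof.* For the first claim take $\beta=O(f,\phi;\cdot)$ and $\int\alpha^\pm\psi^\pm=1$.

For the second, take $f$ of product form. This realizes as an orbital integral every function $\eta(\nu(x_1),\dots,\nu(x_n))\,\omega(\gamma)\phi(x)$, where $\eta$ and $\gamma$ are smooth and compactly supported on the torus and on $H$. These functions approximate every $\beta\in C_c^\infty((D^\times)^n)$. ∎

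## 3. The fundamental lemma

In this section $F$ is $p$-adic, with integers $\mathfrak o$, uniformizer $\varpi$ and odd residue cardinality $q>3$. We take $D=M_2(F)$, $\psi$ of conductor $\mathfrak o$, and $\mathrm{vol}\,H(\mathfrak o)=1$. Let $\phi_0$ be the characteristic function of $M_2(\mathfrak o)^n$. Let $\mathcal H$ be the spherical Hecke algebra of $G=G'$.

**Theorem 3.1.** *For every $T\in\mathcal H$, the pair $(T,\phi_0)$ matches $T$.*

### 3.1. An uncertainty principle

For $x\in D$ put $o(x)=\mathrm{val}\,\nu(x)$.

**Lemma 3.2.** *Let $0\ne\phi\in\mathcal S(D)$. Suppose $o\ge l$ on $\mathrm{supp}\,\phi$ and $o\ge l'$ on $\mathrm{supp}\,\hat\phi$. Then $l+l'\le0$. If $l+l'=0$, then:*

- *(a) $\phi$ and $\hat\phi$ are invariant under scaling by $\mathfrak o^\times$.*
- *(b) If $z\in D$ satisfies $(x,z)\in\varpi^l\mathfrak o$ for every $x\in\mathrm{supp}\,\phi$ with $o(x)=l$, then $o(z)\ge l$.*

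*Proof.* Translating by $D^\times$, we may assume $l=0$. Under $\omega$, the vector $\phi$ is fixed by the lower unipotent matrices with entry in $\mathfrak o$ and by the upper ones with entry in $\varpi^{-l'}\mathfrak o$. If $l'>0$, these generate $\mathrm{SL}_2(F)$. Then $\phi$ is supported on $\nu=0$, which is impossible.

If $l'=0$, they generate $\mathrm{SL}_2(\mathfrak o)$. This gives (a), and also $\hat\phi=\phi$.

For (b), suppose $o(z)<0$. Let $m$ be the minimum of $\mathrm{val}(x,z)$ on the support, attained at $x$, and put $z_0=\varpi^{-m}z$. Since $\phi=\hat\phi$, the function $\phi$ is invariant under translation by $\mathfrak oz_0$. Hence
$$\nu(x+tz_0)=\nu(x)+t(x,z_0)+t^2\nu(z_0)$$
is integral for $t\in\mathfrak o$. So $\nu(z_0)\in\mathfrak o$, which gives $2m\le o(z)<0$.

This polynomial in $t$ and its derivative $(x+tz_0,z_0)$ are both nonzero modulo $\varpi$. As $q>3$, some $t$ makes both values units. The point $x+tz_0$ then contradicts the hypothesis on $z$. ∎

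A *chain* is a tuple $(c_1,\dots,c_n)$ of functions on $(D^\times)^n$ with two properties. First, with the other variables fixed, $c_i$ extends in its $i$-th variable to a Schwartz function on $D$. Let $\hat c_i$ be its Fourier transform in that variable. Second,
$$c_i(x)=\psi\Big(-\frac{(x_i,x_{i+1})}{\nu(x_i)\nu(x_{i+1})}\Big)\,\hat c_{i+1}(x)\qquad(1\le i<n).\tag{3.1}$$
A chain is determined by $c_n$, and also by $\hat c_1$. For fixed $x_1,\dots,x_i$, the function $c_i$ vanishes identically in the remaining variables if and only if $c_n$ does.

**Proposition 3.3.** *A chain is zero if it satisfies both of the following conditions.*

- *On $\mathrm{supp}\,c_n$, we have $o(x_1)\ge1$ and $o(x_1)+\dots+o(x_j)\ge0$ for all $j$.*
- *On $\mathrm{supp}\,\hat c_1$, we have $o(x_1)+\dots+o(x_n)\ge0$.*

*Proof.* Suppose the chain is nonzero. Let $(l_1,\dots,l_n)$ be the lexicographic minimum of $(o(x_j))_j$ on $\mathrm{supp}\,c_n$. Then $l_1\ge1$ and $\sum l_j\ge0$.

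Assume $o(x_j)=l_j$ for $j<i$. As a function of $x_i$, $c_i$ is supported on $o\ge l_i$. If it is nonzero, Lemma 3.2 provides $x_i$ with $o(x_i)\le-l_i$ and $\hat c_i(x)\ne0$. By (3.1), this means $c_{i-1}(x)\neq0$ when $i>1$.

Now take any $x$ with $o(x_j)=l_j$ for $j<i$ and $\hat c_i(x)\ne0$. Replacing $x_{i-1},\dots,x_1$ in turn as just described, we reach $\mathrm{supp}\,\hat c_1$. Hence
$$\sum_{j\ge i}o(x_j)\ \ge\ \sum_{j<i}l_j\ \ge\ -\sum_{j\ge i}l_j .$$
Consequently, when $o(x_j)=l_j$ for $j<i$ and $o(x_j)=-l_j$ for $j>i$, the function $x_i\mapsto c_i(x)$ is either zero or in the equality case of Lemma 3.2, with $l=l_i$.

Start from a point $x\in\mathrm{supp}\,c_n$ realizing the minimum, and replace $x_n,\dots,x_1$ in turn. We obtain $y$ with $o(y_j)=-l_j$ such that
$$c_i(x_1,\dots,x_i,y_{i+1},\dots,y_n)\ne0\ \text{ for all } i,\qquad \hat c_1(y)\ne0 .$$
The last condition gives $\sum l_j\le0$.

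Fix $i<n$, and scale $x_i$ and $y_{i+1}$ by units $s^{-1}$ and $t^{-1}$. By Lemma 3.2(a), $c_i$ is independent of $s$ and $\hat c_{i+1}$ is independent of $t$. Put $r=(x_i,y_{i+1})/(\nu(x_i)\nu(y_{i+1}))$. Then (3.1) gives $\psi(r(s-1)(t-1))=1$ for all units $s,t$. So $r\in\mathfrak o$.

This holds for every $x_i$ in the support with $o(x_i)=l_i$. Lemma 3.2(b), applied to $z=y_{i+1}/\nu(y_{i+1})$, gives $l_{i+1}\ge l_i$. Thus every $l_j\ge1$, a contradiction. ∎

### 3.2. Both orbital integrals belong to chains

**Lemma 3.4.** *Let $n=1$ and $\Phi,\phi\in\mathcal S(D)$. Then $O(\Phi,\phi;\cdot)$ extends to a Schwartz function on $D$, and its Fourier transform is $O(\hat\Phi,\phi;\cdot)$.*

*Proof.* Write matrices by rows, and set
$$\Phi^\sharp(r_1;r_2)=\int_{F^2}\Phi(r_1;r)\,\psi(\det(r;r_2))\,dr .$$
This operation commutes with right translation by $\mathrm{SL}_2$. Fourier inversion gives
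$$|t|\int\Phi(a(t)\mathbf n(m))\psi(tm)\,dm=\int\Phi^\sharp(\mathbf n(m))\psi(tm)\,dm,\qquad (\hat\Phi)^\sharp(h)=\Phi^\sharp(w^{-1}h).$$
The first identity shows that $O(\Phi,\phi;\cdot)=\int_{\mathrm{SL}_2}\Phi^\sharp(h)\,\omega(h)\phi\,dh$. This integral has compact support, so the result is a Schwartz function. The second identity shows that replacing $\Phi$ by $\hat\Phi$ applies $\omega(w)$ to it. ∎

**Proposition 3.5.** *Let $\Phi\in\mathcal S(M_n(D))$ and $\Delta(x)=\prod|\nu(x_j)|^{2(n-j)}$. There are chains $c$ and $c'$ with*
$$c_n=\Delta\,O(\Phi,\phi_0;\cdot),\qquad c'_n=\Delta\,O'(\Phi;\cdot).$$
*Moreover, $\hat c_1(x)$ and $\hat c'_1(x)$ depend only on the values of the entrywise Fourier transform $\mathcal F\Phi$ at matrices of determinant $\prod\nu(x_j)$.*

*Proof.* **Partial Fourier transforms.** Let $\epsilon\in\{1,e\}$. For $d\in(D^\times)^n$ put $p_j=\bar\epsilon\,\bar d_j^{-1}$ and $s_j=\epsilon\,\bar d_{j+1}^{-1}$, and define
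$$t_i(d)=\mathrm{diag}(d)+\sum_{j<i}p_jE_{j+1,j}+\sum_{j\ge i}s_jE_{j,j+1}.$$
Let $\Phi^{[i]}$ be the Fourier transform of $\Phi$ in the entries below the diagonal and in the diagonal entries of index $>i$. Put
$$R_i\Phi(d)=\Phi^{[i]}(t_i(d)),\qquad \hat R_i\Phi(d)=\Phi^{[i-1]}(t_i(d)).$$
The variable $d_i$ occurs only in the entry $(i,i)$ of $t_i(d)$. So $R_i\Phi$ is Schwartz in $d_i$, with Fourier transform $\hat R_i\Phi$.

Let $\Phi^{(i)}$ be the Fourier transform of $\Phi$ in its last $n-i$ rows. By Fourier inversion,
$$\begin{aligned}R_i\Phi(d)&=\int\Phi^{(i)}(X+s_iE_{i,i+1})\,\Xi(X)\,dX,\\ \hat R_{i+1}\Phi(d)&=\int\Phi^{(i)}(X+p_iE_{i+1,i})\,\Xi(X)\,dX .\end{aligned}\tag{3.2}$$
Here $X=\mathrm{diag}(A,B)$ has diagonal $d$, the block $A$ is lower triangular of size $i$, the block $B$ is upper triangular, and
$$\Xi(X)=\psi\Big(\sum_{j<i}(X_{j+1,j},p_j)-\sum_{j>i}(X_{j,j+1},s_j)\Big).$$
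The extra entry in (3.2) is omitted when $i=n$ in the first line, and when $i=0$ in the second.

Write $\rho$ for right translation. If $\det g=1$, then $\rho(g)$ acts on $\Phi^{(i)}$ by multiplying the first $i$ rows by $g$ and the others by $g^{\dagger-1}$. Put $\gamma=d_i^{-1}\epsilon\,\bar d_{i+1}^{-1}$, so that $d_i\gamma=s_i$ and $d_{i+1}\bar\gamma=p_i$. Define
$$g_i=\begin{cases}1+\gamma E_{i,i+1}\in U^+&\text{if }\epsilon=1,\\ 1+\gamma E_{i,i+1}-\bar\gamma E_{i+1,i}\in H&\text{if }\epsilon=e.\end{cases}$$
In the second case $\bar\gamma\gamma=0$. In both cases the action of $g_i$ carries $X+p_iE_{i+1,i}$ to $X+s_iE_{i,i+1}$. Therefore
$$R_i\Phi(d)=\hat R_{i+1}(\rho(g_i)\Phi)(d).\tag{3.3}$$

Below, $A_0$ denotes the leading block of $A$ of size $i-1$.

**The chain $c'$.** Take $\epsilon=1$ and set
$$c'_i(x)=\int_{U^+}R_i(\rho(u)\Phi)(x)\,\psi^+(u)\,du .$$
The support in $u$ is compact, uniformly in $x_i$. Indeed, by (3.2), the matrices $(A_0,0)u$ and $(0,B)u^{\dagger-1}$ are bounded on the support. Gaussian elimination bounds the first $i-1$ rows of $u$ and the last $n-i$ columns of $u^{-1}$, and hence bounds $u$.

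We may therefore take the Fourier transform in $x_i$ under the integral. Since $\tau(\gamma)=(x_i,x_{i+1})/(\nu(x_i)\nu(x_{i+1}))$, identity (3.3) gives (3.1).

**The chain $c$.** Take $\epsilon=e$, view $a_x$ as an element $d\in(D^\times)^n$, and set
$$c_i(x)=|\det a_x|\int_HR_i(\rho(h)\Phi)(a_x)\;\omega(h)\phi_0(x)\,dh .$$
Let $H_i\cong\mathrm{SL}_2$ be the $i$-th diagonal block of $H$. By (3.2), it acts on $R_i\Phi$ by right translation of $d_i$. So the inner integral over $H_i$ has the form treated in Lemma 3.4.

The outer integral over $H_i\backslash H$ has compact support, uniformly in $x_i$. Indeed, $(A_0,0)h$ and $(0,B)h$ are bounded, and hence so are $A_0A_0^\dagger$ and $BB^\dagger$. Since $A_0$ and $B$ are triangular with fixed invertible diagonals, they and their inverses are bounded. So every block row of $h$ except the $i$-th is bounded.

By Lemma 3.4, $c_i$ is Schwartz in $x_i$, and $\hat c_i$ is given by the same integral with $\hat R_i$ in place of $R_i$. Here $g_i=\mathbf n(m)$, where the only nonzero entries of $m$ are $m_{i,i+1}=m_{i+1,i}=1/(\nu(x_i)\nu(x_{i+1}))$. So (3.3) again gives (3.1).

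**The two ends.** The formulas for $c_n$ and $c'_n$ follow from (3.2) with $i=n$, on writing $A=u\,\mathrm{diag}(d)$. The last assertion follows from (3.2) with $i=0$. ∎

### 3.3. Proof of Theorem 3.1

Let $\mathcal M$ be the space of $\Phi$ for which $c=c'$. Let $\Phi_0$ be the characteristic function of $M_{2n}(\mathfrak o)$. We first show that $\Phi_0\in\mathcal M$, by induction on $n$.

The products $\nu(x_1)\cdots\nu(x_j)$ are leading minors of $u^-\mathrm{diag}(x)u^+$. They are also the leading Pfaffians of the symplectic Gram matrix of the rows of $ua_xh$. So they are integral on the supports of both orbital integrals.

Suppose $\nu(x_1)$ is a unit. Then each orbital integral equals $1_{M_2(\mathfrak o)}(x_1)$ times its analogue for $n-1$ at $(x_2,\dots,x_n)$.

- For $O'$, integrality forces $x_1$, the first column of $u^-$ and the first row of $u^+$ to be integral.
- For $O$, it forces the first block row of $h$ to be integral, so $h\in\mathrm{Sp}_{2n-2}(F)H(\mathfrak o)$. We may take $h\in\mathrm{Sp}_{2n-2}(F)$. Then the first block column of $u$ must be integral.

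Since $\mathcal F\Phi_0=\Phi_0$, Proposition 3.3 applies to $c-c'$. Hence $\Phi_0\in\mathcal M$.

Let $P_k$ be multiplication by the characteristic function of $\{\mathrm{val}\det=k\}$. A chain is determined by either of its ends, so $\mathcal M$ is stable under both $P_k$ and $\mathcal F^{-1}P_k\mathcal F$. In particular it contains the unit $P_0\Phi_0$ of $\mathcal H$.

Identify $\mathcal H$ with the symmetric Laurent polynomials in $\alpha_1,\dots,\alpha_{2n}$. Scale the Satake variables so that Tamagawa's identity reads $\Phi_0=\prod(1-\alpha_j)^{-1}$. Then $P_k$ extracts the part of degree $k$.

We have $\mathcal F(T*\Phi_0)=T^\iota*\Phi_0$, where $T^\iota(g)=|\det g|^{-2n}T(g^{-1})$. In our variables, $\alpha_j^\iota=(q\alpha_j)^{-1}$. Hence
$$\mathcal FT=T^\iota\prod_j(-q\alpha_j)^{-1}\sum_{r\ge0}\Gamma_r,\qquad \sum_{r\geq 0}\Gamma_r=\prod_j\frac{1-q\alpha_j}{1-\alpha_j},$$
with $\Gamma_r$ homogeneous of degree $r$.

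For homogeneous $T$, the elements $P_j\mathcal F^{-1}P_k\mathcal FT$ therefore include all the products $q^{-2n}\Gamma_r^\iota\Gamma_sT$. Since
$$\log\sum_r\Gamma_r=\sum_{r\ge1}\frac{1-q^r}{r}\sum_j\alpha_j^r,$$
the $\Gamma_r$ and $\Gamma_r^\iota$ generate $\mathcal H$. So $\mathcal H\subset\mathcal M$. ∎

## 4. Eigendistributions do not vanish on the open cell

In this section $F$ is any local field of characteristic zero. Call a distribution $B$ *spectral* if there is an irreducible unitary representation $\sigma$ such that $\sigma(f)=0$ implies $B(f)=0$.

We treat two cases together: the group $G$ with its lower Borel subgroup $P$, and the group $G'$ with $P=(D^\times)^nU^-$. Write $P=MU_P$.

Grade the Lie algebra so that $\mathfrak g_j$ is the $j$-th subdiagonal, with entries in $F$ or $D$ respectively. Let $\mathsf f\in\mathfrak g_{-1}$ have all entries $1$. Our character of $U_P$ is $\psi_{\mathsf f}(u)=\psi(\mathrm{tr}\,\mathsf f(u-1))$, where $\mathrm{tr}$ is the reduced trace. Nothing below depends on the choice of $\psi$.

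We call $\xi$ *conormal* to a submanifold $C$ at $g$ if $\mathrm{tr}(\xi Y)=0$ whenever $Yg$ is tangent to $C$.

**Lemma 4.1.** *Let $B$ be spectral and left $(U_P,\psi_{\mathsf f})$-equivariant, and let $g\in\mathrm{supp}\,B$. Suppose that near $g$ the support lies in a left $P$-invariant analytic submanifold $C$. Let $\xi$ be conormal to $C$ at $g$, with component $\xi_1\in\mathfrak g_1$. Then $\mathsf f+\xi_1$ is nilpotent.*

*Proof.* Suppose not. Choose an analytic function $\mathsf F$ near $Pg$ on the flag variety that vanishes on $C$ and has differential $\xi$. We show that $B=0$ near $g$, a contradiction.

**Archimedean case.** View the group as a real group, and take real parts of $\mathsf F$ and of traces. Choose a homogeneous invariant polynomial $p$, of degree $k>0$, with $p(\mathsf f+\xi_1)\ne0$. The grading forces $k$ to be even. A central element $z$ of the enveloping algebra with symbol $p$ acts on $B$ by a scalar.

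Expand $z$ in monomials $Y^-Y^0Y^+$, ordered by the sign of the grading, and let it act by left differentiation. The factor $Y^+$ acts on $B$ by a scalar, which is zero unless all factors of $Y^+$ lie in $\mathfrak g_1$. The factor $Y^0$ is tangent to $\{\mathsf F=0\}$.

Every monomial has total grade zero. So in each surviving monomial $Y^-$ has at most $k/2$ factors. Equality holds only when $Y^0=1$ and all $k$ factors lie in $\mathfrak g_{\pm1}$.

The resulting operator has order $k/2$ transversal to $\{\mathsf F=0\}$. Its transversal symbol is a function whose value at $g$ is a nonzero multiple of $p(\mathsf f+\xi_1)$. Near $g$, this operator strictly raises the transversal order of every nonzero distribution supported on the hypersurface. So $B=0$ near $g$.

**Nonarchimedean case.** Let $\mathfrak A=\bigoplus\mathfrak A_j$ be the standard maximal order. For $m\gg c\gg0$, consider the character
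$$1+Y\longmapsto\psi\big(\varpi^{-m}\mathrm{tr}((\mathsf f+\xi_1)Y)\big)\qquad\text{of }\ 1+\varpi^{m-c}\mathfrak A .$$
It does not occur in $\sigma$. Indeed, $\sigma$ is generated by a vector fixed by some $1+\varpi^r\mathfrak A$. If the character occurred, it would be trivial on the intersection with a conjugate of that group. By duality of lattices, $\mathsf f+\xi_1+\varpi^c\mathfrak A^\perp$ would then meet a conjugate of $\varpi^{m-r}\mathfrak A^\perp$. Comparing characteristic polynomials rules this out.

Conjugating by a diagonal element, we obtain a group and a character
$$J=1+\bigoplus_j\varpi^{m(1-j)-c}\mathfrak A_j,\qquad \vartheta(1+Y)=\psi\big(\mathrm{tr}((\mathsf f+\varpi^{-2m}\xi_1)Y)\big).$$
Since $B$ is spectral, it kills every right translate of $\vartheta^{-1}1_J$.

Let $\bar P$ be the opposite parabolic and put $J^-=J\cap\bar P$. Then $J=(J\cap U_P)J^-$, and $\vartheta=\psi_{\mathsf f}$ on the first factor. On $U_P\bar Pg$ write $B=\psi_{\mathsf f}\otimes B^-$. Then $B^-$ kills every right translate of $\vartheta^{-1}1_{J^-}$.

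The unipotent part of $j\in J^-$ lies in $1+\varpi^{2m-c}\mathfrak A_{-1}+\varpi^{3m-c}\mathfrak A$. Since $\mathsf F$ is left $M$-invariant, Taylor's formula gives
$$\vartheta(j)=\psi\big(\varpi^{-2m}(\mathsf F(jg')-\mathsf F(g'))\big).$$
This holds for all large $m$ and for all $g'$ in a neighbourhood of $g$ independent of $m$.

So $\vartheta(j)$ is constant on $\{j\in J^-:jg'\in\mathrm{supp}\,B\}$. Hence $B^-$ kills the characteristic function of every coset of $J^-$ near $1$. The groups $J^-$ shrink to $1$ as $m\to\infty$, so $B=0$ near $g$. ∎

**Proposition 4.2.** *Let $B\ne0$ be spectral.*

- *(a) If $B$ is a left $(N,\psi_N)$-equivariant distribution on $G$, then it is nonzero on $G^{\rm reg}$.*
- *(b) If $B$ is a left $(U^-,\psi^-)$-equivariant and right $(U^+,\psi^+)$-equivariant distribution on $G'$, then it is nonzero on $G'^{\rm reg}$.*

*Proof.* Suppose not. Consider the finitely many double cosets $PgH$ in case (a), and $Pg\bar P$ in case (b). Among those meeting the support, choose one, $C$, of maximal dimension. It is not open. Near any $g\in C\cap\mathrm{supp}\,B$, the support lies in $C$.

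**(a)** Let $A$ be the symplectic Gram matrix of the rows of $g$. The conormal vectors are the strictly lower triangular matrices of the form $AZ$ with $Z$ alternating. Left translation by $P$ does not change which entries of $\xi_1$ are nonzero. So for the computation we may take $A$ monomial, attached to a fixed-point-free involution $s\ne(12)(34)\cdots$.

Let $k$ be the least odd index with $s(k)\ne k+1$, and put $i=s(k)-1$. Then $i>k$ and $s(i)>k$. Taking $Z=E_{ki}-E_{ik}$ gives the conormal vector
$$\xi=\alpha E_{i+1,i}+\beta E_{s(i),k},\qquad\alpha\beta\ne0 .$$
The second term has grade $1$ only if $s(i)=k+1$, and in that case $i>k+1$. So $\mathsf f+\xi_1$ is block triangular with a diagonal block $\left(\begin{smallmatrix}0&1\\\alpha&0\end{smallmatrix}\right)$. This contradicts Lemma 4.1.

**(b)** Let $V=D^n$ and $d=1$ if $D$ is division, with dimensions counted over $D$. Let $V=F^{2n}$ and $d=2$ if $D$ is split.

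The groups $P$ and $P'=g\bar Pg^{-1}$ stabilize increasing flags $V_\bullet$ and $V'_\bullet$, with graded pieces of dimension $d$. The two characters define isomorphisms
$$\mathsf f:\mathrm{gr}_i\to\mathrm{gr}_{i+1},\qquad \mathsf f':\mathrm{gr}'_j\to\mathrm{gr}'_{j+1}.$$
Split both flags by a decomposition $V=\bigoplus V_{ij}$, and put $m_{ij}=\dim V_{ij}$.

The conormal space of $C$ is the intersection of the two nilradicals. It contains $\mathrm{Hom}(V_{i+1,j},V_{ik})$ for $k<j$. Lemma 4.1 gives $\mathrm{tr}(\mathsf f\xi_1)=0$ for all such $\xi$. Thus $\mathsf f$ preserves the filtrations induced by $V'_\bullet$. Applying the lemma to $B(g^{-1})$ shows that $\mathsf f'$ preserves the filtrations induced by $V_\bullet$. Both statements hold at every point of $C\cap\mathrm{supp}\,B$.

Since $C$ is not open, there is a least $s$ with $m_{rs}<d$, where $r=n+1-s$. Injectivity of $\mathsf f$ and surjectivity of $\mathsf f'$ give
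$$m_{1s}\le\dots\le m_{rs},\qquad m_{rs}\ge m_{r,s+1}\ge\dots\ge m_{rn}.$$
Each of these sequences has sum $d$. For $d=1$ this is impossible. For $d=2$ it forces $m_{r-1,s}=m_{rs}=m_{r,s+1}=1$, and $\mathsf f(V_{r-1,s})=V_{rs}$.

The subspace $V_{r-1}$ induces lines $L_s\subset\mathrm{gr}'_s$ and $L_{s+1}\subset\mathrm{gr}'_{s+1}$. On the support we have $\mathsf f'L_s=L_{s+1}$. This equation defines a smooth left $P$-invariant hypersurface $C_1\subset C$.

The derivative of the equation along $Y\in\mathrm{Lie}\,P'$ is a combination, with nonzero coefficients, of the entries $V_{r-1,s}\to V_{rs}$ and $L_{s+1}\to V_{r,s+1}$ of $Y$. So $C_1$ has a conormal vector $\xi$ that is the sum of nonzero maps $V_{rs}\to V_{r-1,s}$ and $V_{r,s+1}\to L_{s+1}$.

On the subquotient $\mathrm{gr}_{r-1}\oplus\mathrm{gr}_r$, the operator $\mathsf f+\xi_1$ interchanges the lines $V_{r-1,s}$ and $V_{rs}$. It is therefore not nilpotent. This contradicts Lemma 4.1 applied to $C_1$. ∎

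## 5. Proof of Theorem B

We return to the number field $F$. Put $K_f(x,y)=\sum_{\gamma\in G(F)}f(x^{-1}\gamma y)$, and use the same notation on $G'$.

The following lemma lets us isolate $\pi$ without computing the continuous spectrum.

**Lemma 5.1.** *Let $\pi$ be unramified at a finite place $v_0$. For $f\in C_c^\infty(G(\mathbb A))$ that is right invariant under $G(\mathfrak o_{v_0})$, and any Schwartz function $\phi$, put*
$$Q_f(g)=\int_{[H]}K_f(h,g)\,\theta(h,\phi)\,dh .$$
*There is $T_0\in\mathcal H_{v_0}$, with nonzero eigenvalue on $\pi_{v_0}$, such that $Q_{f*T_0}$ is bounded for all such $f$ and $\phi$.*

*Proof.* With $q=q_{v_0}$ and $\alpha_I=\prod_{i\in I}\alpha_i$, take
$$T_0=\prod_{k=1}^n\prod_{I,J}\big(\alpha_I/\alpha_J-q^{-k}\big),$$
where $I,J$ run over the disjoint $k$-element subsets of $\{1,\dots,2n\}$. The Satake parameters of $\pi_{v_0}$ have absolute values strictly between $q^{-1/2}$ and $q^{1/2}$ [JS]. So the eigenvalue of $T_0$ is nonzero.

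Reorder the basis so that a Siegel set $\mathfrak S$ of $H$ lies in one of $G$. Write its torus part as $\mathrm{diag}(t_1,\dots,t_n,t_n^{-1},\dots,t_1^{-1})$, which scales $x_j$ by $t_j$ in the Schrödinger model. Let $P_k=M_kN_k$ be the parabolic of type $(k,2n-2k,k)$. Put
$$H^k=H\cap P_k,\qquad z_k(t)=\mathrm{diag}(t1_k,1_{2n-2k},t^{-1}1_k).$$

Let $\theta_k$ be the part of the theta series with $x_1=\dots=x_k=0$. It is left invariant under $H^k(F)$ and under $(H\cap N_k)(\mathbb A)$. It satisfies $\theta_k(z_k(t)h)=|t|^{2k}\theta_k(h)$. On $\mathfrak S$ we have $\theta-\theta_k=O(\|h\|^A|t_k|^{-R})$, for some $A$ and every $R$.

Define
$$Q_f^k(g)=\int_{[N_k]}\int_{H^k(F)\backslash H(\mathbb A)}\ \sum_{\gamma\in P_k(F)}f(h^{-1}\gamma ug)\,\theta_k(h)\,dh\,du .$$
At $z_k(t)$ we have $\delta_{P_k}^{1/2}=|t|^{k(2n-k)}$ and $\delta_{H^k}=|t|^{k(2n-k+1)}$. A change of variables therefore gives
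$$Q^k_f(z_k(t)g)=\delta_{P_k}^{1/2}(z_k(t))\,|t|^k\,Q_f^k(g).$$
On left $N_k(\mathbb A)$-invariant functions, $\mathcal H_{v_0}$ acts through the Hecke algebra of $M_k$. In that algebra the normalized translation by $z_k(\varpi)$ is one of the elements $\alpha_I/\alpha_J$. Hence $Q^k_{f*T_0}=0$.

The function $Q_f$ has uniform moderate growth and is supported on $G(F)\,\mathfrak S\,\mathrm{supp}f$. Let $g\in h_0\,\mathrm{supp}f$ with $h_0\in\mathfrak S$. Suppose the $k$-th simple root of $H$ takes the largest value $Y$ at $h_0$. Then $\|g\|$ is bounded by a power of $Y$. For large $Y$ we make three observations.

1. By [MW, I.2.10], $Q_f(g)$ differs from its constant term along $P_k$ by $O(Y^{-R})$.
2. Suppose $h\in\mathfrak S$, $u$ lies in a fixed compact subset of $N_k(\mathbb A)$, and $f(h^{-1}\gamma ug)\neq0$. By reduction theory, $\gamma\in P_k(F)$ and the torus parts of $h$ and $h_0$ are at bounded distance. So the constant term is the integral defining $Q_f^k$, with $\theta$ in place of $\theta_k$.
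3. On this support $|t_k|\gg Y^{1/2}$. So replacing $\theta$ by $\theta_k$ costs $O(Y^{-R})$.

Thus $Q_f(g)=Q^k_f(g)+O(Y^{-R})$. Apply this to $f*T_0$. ∎

Let $\omega_\pi$ be the central character of $\pi$, and put
$$\tilde K_f(x,y)=\int_{F^\times\backslash\mathbb A^\times}K_f(x,zy)\,\omega_\pi^{-1}(z)\,dz.$$
Let $K^\pi_f$ be its orthogonal projection to $\pi$ in the variable $y$. This is the kernel of $f$ acting on $\bar\pi$. Define $K^{\pi^D}_{f'}$ in the same way. With $w_0\in G'(F)$ the antidiagonal permutation matrix, set
$$\varphi_f(y)=\int_{[N]}K_f^\pi(u,y)\,\psi_N^{-1}(u)\,du\ \in\pi,\qquad \kappa_{f'}(x,y)=K^{\pi^D}_{f'}(xw_0,y)\ \in\Pi .$$

**Proposition 5.2.** *Let $S$ be a finite set of places outside which $\pi$ is unramified and the hypotheses of §3 hold. Let $f,\phi,f'$ be factorizable. Assume that outside $S$ the functions $f_v,f'_v$ are the units of $\mathcal H_v$ and $\phi_v=\phi_0$. Assume that for $v\in S$ the functions $f_v,f'_v$ are regular and $(f_v,\phi_v)$ matches $f'_v$. Then*
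$$\Theta(\varphi_f,\phi)=\mathrm{Sh}_2\,\kappa_{f'} .$$

*Proof.* Fix $b=(b_1,b_2)$. Put $\ell=\Theta(\cdot,\phi)(b)$ and $\ell'=\mathrm{Sh}(\cdot)(b_2)$. Consider the Poincaré series
$$p=\int_{[N]}K_f(u,\cdot)\,\psi_N^{-1}(u)\,du,\qquad p'=\int_{[U^-]}K_{f'}(ub_1,\cdot)\,\psi^-(u)^{-1}\,du .$$
The first has compact support, and the second is rapidly decreasing.

**Geometric sides.** Only regular $\gamma$ contribute. Unfolding on $G'$ gives
$$\ell'(p')=\sum_{x\in(D^\times)^n}O'(f';b_1^{-1}xb_2).$$

On $G$, the regular double cosets are $N(F)a(t)H(F)$ with $t\in(F^\times)^n$. The stabilizer in $H$ is $N_0=\{\mathbf n(m):m\text{ diagonal}\}$, and $N=UN_0$. Integration over $[N_0]$ selects the terms of the theta series with $\nu(x_j)=t_j$ for all $j$. Hence
$$\ell(p)=\sum_{x\in(D^\times)^n}\int_{U(\mathbb A)}\int_{H(\mathbb A)}f(ua_xha_\mu)\,\psi_N(u)\,\omega(h)\phi^b(x)\,dh\,du=\sum_{x}O(f,\phi;b_1^{-1}xb_2).$$

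Both formulas remain valid after applying $T\in\mathcal H^S=\bigotimes_{v\notin S}\mathcal H_v$. By Theorem 3.1,
$$\ell(Tp)=\ell'(Tp')\qquad(T\in\mathcal H^S).\tag{5.1}$$
Replace $b_2$ by $zb_2$ and integrate against $\omega_\pi^{-1}(z)$. Then (5.1) holds with $\tilde K$ in place of $K$ in the definitions of $p$ and $p'$. From now on $p$ and $p'$ have this meaning, so they lie in the $L^2$-spaces with central character $\omega_\pi$.

**Isolating $\pi$.** Choose $v_0\notin S$, and take $T_0$ from Lemma 5.1. Apply the Dixmier–Malliavin theorem to $f$ and $f'$. It writes $p$ and $p'$ as finite sums $\sum\rho(f_j)p_j$ and $\sum\rho(f'_j)p'_j$. Here $p_j,p_j'$ are again Poincaré series, and $f_j,f'_j$ are compactly supported test functions equal to the unit outside $S$.

The functionals $\ell'\circ\rho(f'_j)T_0$ are $L^2$-bounded, because $[U^+]$ is compact. The functionals $\ell\circ\rho(f_j)T_0$ are also $L^2$-bounded. Indeed, by Lemma 5.1 they are integration against bounded functions, supported where $|\det|^{\pm1}$ is bounded.

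The commutative $*$-algebra $\mathcal H^S$ acts on the vectors spherical outside $S$ in the direct sum of the two $L^2$-spaces. Let $E$ be the projection onto the joint eigenspace with the eigenvalues of $\pi$. By the bicommutant theorem, $E$ is a strong limit of elements of $\mathcal H^S$. So (5.1) gives
$$\ell(T_0Ep)=\ell'(T_0Ep').$$

This eigenspace is the spherical part of the closure of $\pi\oplus\pi^D$. That follows from Langlands' spectral decomposition, the classification theorem of [JS], and the global Jacquet–Langlands correspondence with multiplicity one [BR]. The last reference also shows that $\pi^D$ is cuspidal.

So $Ep=\varphi_f$ and $\ell'(Ep')=\mathrm{Sh}_2\kappa_{f'}(b)$. Cancel the nonzero eigenvalue of $T_0$. ∎

*Proof of Theorem B.* We use the Hahn–Banach theorem.

(1) Let $\ell\ne0$ be a continuous functional on $\pi$. The $\varphi_f$ span an invariant subspace, which is nonzero because $\pi$ is generic. So $\ell(\varphi_f)\ne0$ for some factorizable $f$. Choose $S$ large enough for Proposition 5.2.

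With the other components fixed, $f_v\mapsto\ell(\varphi_f)$ is a spectral, left Whittaker-equivariant distribution. By Proposition 4.2(a), we can make $f_v$ regular at each $v\in S$ in turn while keeping $\ell(\varphi_f)\neq0$. Lemma 2.1 and Proposition 5.2 then give $\Theta(\varphi_f,\phi)\in\mathrm{Sh}_2(\Pi)$. So $\ell$ does not vanish on the subspace in question.

(2) Suppose a continuous functional $\ell\ne0$ on $\Pi$ vanishes on the subspace in question. Then it kills $\ker\mathrm{Sh}_2$, so it is equivariant under $U^+(\mathbb A)\times U^+(\mathbb A)$.

The $\kappa_{f'}$ span a dense subspace of $\Pi$. The distributions $f'_v\mapsto\ell(\kappa_{f'})$ satisfy the hypotheses of Proposition 4.2(b). Apply that proposition and Lemma 2.1 at each $v\in S$ in turn. We obtain regular matching data with $\phi\in\mathcal S_0$ and $\ell(\kappa_{f'})\ne0$. This contradicts Proposition 5.2. ∎

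## 6. Proof of Theorem A

Now $n=3$. Put $\tilde H=\mathrm{GSp}_6$. Let $I(s)$ be the normalized induction of $\delta^{s/4}$ from the Siegel parabolic, where $\delta$ is its modulus character. For a standard $K$-finite section $\Psi$, with Eisenstein series $E(g,\Psi_s)$, put
$$Z(s,\varphi,\Psi)=\int_{\mathbb A^\times\tilde H(F)\backslash\tilde H(\mathbb A)}\varphi(g)\,E(g,\Psi_s)\,\chi^{-1}(\mathrm{sim}\,g)\,dg .\tag{6.1}$$
This is holomorphic at the central point $s=0$. We use two published results.

**The integral representation** ([GR]; we normalize $s$ as in [ZL]). For factorizable data unramified outside $S$,
$$Z(s,\varphi,\Psi)=\frac{L^S(\frac{s+1}2)}{\zeta^S(s+2)\,\zeta^S(2s+2)}\prod_{v\in S}Z_v(s,W_v,\Psi_v),\tag{6.2}$$
where $\prod W_v$ is the Whittaker function of $\varphi$. Each $Z_v$ is meromorphic, and for suitable data it does not vanish at $s=0$.

In the antidiagonal realization of $\tilde H$, and after a change of variables, the local integral is
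$$Z_v=\int_{F_v^\times N_{\tilde H}\backslash\tilde H}W_v(g)\,\chi_v^{-1}(\mathrm{sim}\,g)\int_{F_v}\Psi_{v,s}(w_3x_3(r)g)\,\psi_v(r)\,dr\,dg .\tag{6.3}$$
Here $N_{\tilde H}$ is the maximal unipotent subgroup, and $w_3$ and $x_3$ belong to the long simple root. A torus translation shows that ramification of $\psi_v$ changes the unramified formula only by an exponential factor.

**The Siegel–Weil formula** ([KR]; [HK, Theorems 4.1 and 4.2] for similitudes and general $F$). The space $I(0)$ is a direct sum of irreducible spaces $\bigotimes_vI(D_v)$. The sum runs over families of local quaternion algebras that are split almost everywhere. At $s=0$, the Eisenstein series vanishes on the families with an odd number of division algebras.

For a global $D$, the summand $I(D)$ is spanned by $K_\infty$-translates of the sections $\Psi_\phi$ with $\Psi_\phi(h)=\omega(h)\phi(0)$ on $H$, where $\phi\in\mathcal S_0$. The function $E(\cdot,\Psi_\phi)$ is a nonzero multiple of the theta integral of $\phi^\flat$ over $[\mathrm O(D)]$.

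Here $\phi^\flat=\phi$ if $D$ is division. If $D$ is split, $\phi^\flat$ is obtained from $\phi$ by a normalized Hecke operator at one good place, which makes the theta kernel rapidly decreasing on $[\mathrm O(D)]$ [I, §1]. In both cases $\phi^\flat$ is a finite linear combination of $\mathrm{SO}(D)$-translates of $\phi$, with coefficients summing to $1$.

### 6.1. The see-saw

**Proposition 6.1.** *$D$ is distinguished if and only if $Z(0,\cdot,\cdot)$ is nonzero on $\pi\times I(D)$.*

*Proof.* Since $3<\dim D$, the determinant character of $\mathrm O(D_v)$ is not a quotient of $\mathcal S(D_v^3)$ [SZ]. So the theta integral may be taken over $[\mathrm{SO}(D)]$. We have $\mathrm{GSO}(D)/\mathbb G_m=PD^\times\times PD^\times$. Interchanging the integrals, as in [HK, Lemma 5.1], gives
$$Z(0,\varphi,\Psi_\phi)=c\int_{[PD^\times]^2}\Theta(\varphi,\phi^\flat)(b)\,\chi^{-1}(\mu)\,db,\qquad c\ne0 .$$

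Suppose that a finite sum $\sum\Theta(\varphi_j,\phi_j)$ equals $\mathrm{Sh}_2\kappa$. Since $\kappa$ is cuspidal, this function is rapidly decreasing. Use the same regularizing operator for all $\phi_j$. It replaces the function by a combination of translates with the same integral. Hence
$$\sum_jZ(0,\varphi_j,\Psi_{\phi_j})=c\,(\overline{\mathcal P}_D\otimes\mathcal P_D)(\kappa).\tag{6.4}$$

Suppose $Z(0,\cdot,\cdot)$ is nonzero on $\pi\times I(D)$. Then $Z(0,\cdot,\Psi_\phi)$ is a nonzero continuous functional for some factorizable $\phi$. Theorem B(1) and (6.4) show that $\mathcal P_D\ne0$ on $\pi^D$. In particular $\pi^D\neq0$.

Conversely, suppose $\mathcal P_D\ne0$ on $\pi^D$. Theorem B(2) provides $\kappa$ to which (6.4) applies and for which its right side is nonzero. ∎

### 6.2. Parts 1 and 2

The existence criterion in part 1 follows from Proposition 6.1 and the decomposition of $I(0)$.

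For uniqueness, suppose $D$ and $D'$ are both distinguished, with $D_v\not\cong D'_v$. Choose factorizable data in $\pi\times I(D)$ and in $\pi\times I(D')$ whose zeta integrals are nonzero at $0$. Interchange their components at $v$. By (6.2), the product of the two zeta integrals is unchanged. But both new families have an odd number of division algebras, so both new integrals vanish at $0$. This is a contradiction, and part 1 is proved.

For part 2, choose data at the places of $S$ whose local integrals do not vanish at $0$. By (6.2), $Z(0,\varphi,\Psi)\neq0$. Now apply part 1.

### 6.3. Part 3

**Lemma 6.2.** *If $\Lambda(\pi_v)<\frac12$, then every $Z_v(s)$ is holomorphic at $0$. If $v$ is finite, then $Z_v(s)/L_v(\frac{s+1}2)$ is holomorphic at $0$ without any hypothesis on $\Lambda(\pi_v)$.*

*Proof.* Apply the Iwasawa decomposition to (6.3). On the torus of $\tilde H$, the simple roots of $\mathrm{GL}_6$ take values $(a,b,c,b,a)$. We have
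$$\delta_{B_G}^{1/2}=|a|^5|b|^8|c|^{9/2},\qquad \delta_{B_{\tilde H}}=|a|^6|b|^{10}|c|^6 .$$
Write $W_v=\delta_{B_G}^{1/2}W^\circ$.

Since $\pi_v$ is unitary and generic, $\lambda_{7-j}=-\lambda_j$ and $\lambda_1<\frac12$. We use the standard asymptotics of Whittaker functions, given by [W, §15.2] at archimedean places and by Jacquet modules at finite places. They show that $W^\circ$ decreases rapidly when any of $|a|,|b|,|c|$ is large, and that for bounded $a,b,c$,
$$W^\circ\ll|a|^{-2\lambda_1-\varepsilon}\,|b|^{-2(\lambda_1+\lambda_2)-\varepsilon}\,|c|^{-\Lambda(\pi_v)-\varepsilon}.$$

The inner integral in (6.3) converges absolutely for $\mathrm{Re}\,s>-1$. For real $s$, its product with $\delta_{B_G}^{1/2}\delta_{B_{\tilde H}}^{-1}$ is
$$O\big(|a|^{s+1}|b|^{2s+2}|c|^{(s+1)/2}\big).$$
Near $s=0$ the integrals over $a$ and $b$ therefore always converge. The integral over $c$ converges if $\Lambda(\pi_v)<\frac12$. This proves the first claim.

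Now let $v$ be finite. For small $c$, the same product equals
$$|a|^{s+1}|b|^{2s+2}\big(A_1(s)|c|^{(s+1)/2}+A_2(s)|c|^{3(s+1)/2}\big),$$
with $A_1,A_2$ holomorphic at $0$. The second term gives a convergent integral, since $\Lambda(\pi_v)<\frac32$.

For the first term, write $\pi_v=\delta_1\times\dots\times\delta_r$ with each $\delta_j$ essentially square-integrable, and let $\sigma_j$ be the Weil–Deligne parameter of $\delta_j$. By the geometric lemma, the normalized Jacquet module of type $(3,3)$ has a filtration with pieces indexed by certain tuples $(k_j)$ with $\sum k_j=3$. On each piece the centre of the first $\mathrm{GL}_3$ acts by $\prod\det\sigma'_j$, where $\sigma'_j\subset\sigma_j$ is the subrepresentation of dimension $k_j$.

A vector with zero image in this Jacquet module has Whittaker function vanishing for small $c$, uniformly in $a$ and $b$. So the order of the pole of $Z_v$ at $0$ is at most the number of pieces with character $\chi_v|\cdot|^{-1/2}$.

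Each such piece gives a line $\bigotimes\det\sigma'_j$ in $\wedge^3(\bigoplus\sigma_j)$, killed by monodromy and carrying that character. These lines lie in the distinct summands $\bigotimes\wedge^{k_j}\sigma_j$. Each therefore contributes a pole of $L_v$ at $\frac12$. This proves the second claim. ∎

Finally, suppose that a distinguished $D$ exists and that $\Lambda(\pi_v)<\frac12$ for all $v\in S$. By part 1, $Z(0,\varphi,\Psi)\ne0$ for some factorizable data, unramified outside a finite set $S'\supset S$. By (6.2),
$$Z(s,\varphi,\Psi)=\frac{L^S(\frac{s+1}2)}{\zeta^{S'}(s+2)\,\zeta^{S'}(2s+2)}\ \prod_{v\in S}Z_v(s)\prod_{v\in S'\smallsetminus S}\frac{Z_v(s)}{L_v(\frac{s+1}2)} .$$
By Lemma 6.2, every factor other than $L^S$ is holomorphic at $0$. So $L^S$ does not vanish at $\frac12$, which is part 3.

When $\Lambda(\pi_v)<\frac12$, the value $L_v(\frac12)$ is finite and nonzero. The last assertion of Theorem A follows by taking $S$ to be the set of archimedean and ramified places. ∎
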